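\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Pk}{\mathcal{P}}
\newcommand{\Model}{\mathsf{Model}}
\newcommand{\Planted}{\mathsf{Planted}}
\newcommand{\Pinned}{\mathsf{Pinned}}
\newcommand{\Complete}{\mathsf{Complete}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Olog}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}

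\title{Planted Orthogonal Vectors, Juntas, and Public-Key Encryption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Public-key encryption built on a fine-grained hardness assumption alone has so far offered at most a quadratic gap between the honest parties and the attacker. We give a scheme with an arbitrarily large polynomial gap. Its public key is a planted $k$-Orthogonal Vectors ($k$-OV) instance of constant density and dimension $kn$. The honest parties run in time $O(n^2)$, and security requires only that the time exponent of the planted problem be unbounded as $k$ grows.

This assumption concerns a higher dimension than the planted $k$-OV conjecture of K\"uhnemann, Polak, and Rosen, and we do not derive it from that conjecture. We show that the scheme can instead be based on either of two older problems: planted $k$-SUM with $\Olog(n)$-bit integers, or learning juntas. In particular, \emph{public-key encryption and oblivious transfer exist unless $\sqrt{\log n}$-juntas can be learned from uniform examples in polynomial time.}

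We also give a reduction to planted $k$-OV with its original parameters. In every superlogarithmic dimension, the decision problem is at least as hard, up to a factor $n^{o(1)}$, as learning a worst-case $(k-1)$-junta.
\end{abstract}

\section{Introduction}

Public-key encryption is known from only a few families of computational problems, and a single algorithmic discovery can remove a whole family. Fine-grained cryptography~\cite{BRSV17,LLW19} looks for further candidates among problems that are solvable in polynomial time, but apparently only with a large exponent. A scheme whose users spend time $N$ and whose attackers need time $N^c$ is useful if $c$ is large enough.

The first such scheme was Merkle's~\cite{Merkle78}, with $c=2$, and Barak and Mahmoody~\cite{BM09} proved that a random oracle gives nothing better. LaVigne, Lincoln, and Vassilevska Williams~\cite{LLW19} approached $c=2$ from the hardness of planted Zero-$k$-Clique. Their gap stays below quadratic however large $k$ is. K\"uhnemann, Polak, and Rosen~\cite{KPR25} introduced the planted $k$-OV problem partly in the hope of passing this limit, and they ask:
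\begin{center}
\emph{Can a fine-grained assumption give encryption with superquadratic security?}
\end{center}

Recent algorithms have made the choice of assumption more delicate. The 3SUM, APSP, and Zero-$k$-Clique hypotheses are false~\cite{AV26}, and refutations of the Exponential Time Hypothesis and of the Hyperclique Hypothesis have been announced (see~\cite{OpenAI26,Fischer26}). We therefore avoid assuming that any particular exponent is optimal. Each of our hypotheses says only that an exponent is unbounded as $k$ grows.

\subsection{The planted $k$-OV problem and the junta problem}

An instance of $k$-OV consists of $k$ lists of $n$ vectors in $\{0,1\}^d$. A solution is a choice of one vector per list such that no coordinate is $1$ in all $k$ of them. In the \emph{model distribution} of~\cite{KPR25} all entries are independent and $p$-biased, that is, equal to $1$ with probability $p$. The \emph{planted distribution} hides a solution so that any $k-1$ of its vectors still have independent $p$-biased entries. The conjecture of~\cite{KPR25} is that telling the two apart takes time $n^{k-o(1)}$ when $k$ is fixed and
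\begin{equation}\label{eq:kpr}
d=\alpha\log n,\qquad p=\bigl(1-2^{-2k/\alpha}\bigr)^{1/k},\qquad \alpha=\alpha(n)=\omega(1).
\end{equation}
These parameters provide, up to a constant factor, the fewest coordinates that make the solution unique. We will also use the same distributions with $p$ and $d$ chosen independently.

\paragraph{Learning juntas.}
A \emph{$k$-junta} is a Boolean function of $n$ variables that depends on at most $k$ of them. The junta problem asks to identify such a function from uniformly random labeled examples. Exhaustive search takes time about $n^k$. Mossel, O'Donnell, and Servedio~\cite{MOS04} lowered the exponent to about $0.7k$, and Valiant~\cite{Valiant15} to $0.6k$. Newer algebraic algorithms may lower it further, but we know of no algorithm whose exponent stays bounded as $k$ grows. The problem has been a source of candidate private-key primitives since the work of Blum et al.~\cite{BFKL93}.

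\paragraph{Earlier encryption schemes.}
Two earlier constructions start from problems close to ours, and both need a second assumption. Applebaum, Barak, and Wigderson~\cite{ABW10} combine the hardness of learning juntas with the hardness of detecting a planted non-expanding set in an unbalanced graph. Agrawal et al.~\cite{ASSVV24} combine planted $k$-XOR with learning parity with noise (LPN).

The design of our scheme goes back to Alekhnovich~\cite{Alekhnovich03}. For $p=1/2$ it is essentially the variant with sparse secrets and constant noise used by Yu and Zhang~\cite{YZ16}, who prove security from subexponential hardness of LPN. Degwekar, Vaikuntanathan, and Vasudevan~\cite{DVV16} proposed a related noiseless scheme against constant-depth circuits, which Lin~\cite{Lin26} proved secure in that model. Our contribution is the extension of this design to planted $k$-OV, and the reductions that base it on a single fine-grained problem against general algorithms.

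\subsection{Our results}

\paragraph{An arbitrary polynomial gap.}
For fixed $k$ and $p$, our scheme has keys of size $O(n^2)$, and all its algorithms run in time $O(n^2)$. An attack in time $T$ with advantage $\eps$ gives an algorithm for planted $k$-OV in dimension $kn$ with time $T+O(n^2)$ and advantage $\Omega(\eps/(n\log^2 n))$ (Theorem~\ref{thm:security}). If the exponent of this problem is unbounded, then every polynomial gap is attained (Corollary~\ref{cor:ov}). The same holds if the exponent of planted $k$-SUM with $O(n\log^2n)$-bit integers is unbounded (Theorem~\ref{thm:sum}).

For constant $k$ these parameters lie outside~\eqref{eq:kpr}. For a suitable $k\approx\log n$ they satisfy~\eqref{eq:kpr} exactly, and polynomial hardness of that distribution gives public-key encryption in the standard sense (Corollary~\ref{cor:log}).

\paragraph{Encryption from juntas alone.}
Our main result, Theorem~\ref{thm:junta}, concerns a noisy version of the same scheme. An attack in time $T$ with advantage $\eps$ learns \emph{every} $(k-1)$-junta in time
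\[
2^{O(k^2)}\,\eps^{-2}\,(T+n^2)\log^6 n .
\]
For fixed $k$ and constant $\eps$, this loses only logarithmic factors once $T\ge n^2$. Hence the gap is superquadratic as soon as juntas of some fixed size need time $n^{4+\Omega(1)}$.

For $k\approx\sqrt{\log n}$ the scheme still runs in polynomial time. We obtain standard public-key encryption, and also oblivious transfer (Section~\ref{sec:ot}), unless $\sqrt{\log n}$-juntas are learnable in polynomial time. To our knowledge, hardness of learning juntas was not previously known to imply public-key encryption by itself. Compared with~\cite{ABW10}, we need no assumption about graphs, but we need hardness for juntas of size $\sqrt{\log n}$, whereas they allow size $O(\log n)$.

\paragraph{Hardness with the original parameters.}
Fix $k$ and any $\alpha=\omega(1)$ in~\eqref{eq:kpr}. We show that an algorithm deciding planted $k$-OV in time $T$, with any constant success probability above $1/2$, learns every $(k-1)$-junta in time $(T+nd)\,n^{o(1)}$ (Theorem~\ref{thm:low}). This gives a partial answer to the question in~\cite{KPR25} about worst-case to average-case reductions. The junta is worst-case, although its examples are random. The reduction cannot prove the full conjecture, because juntas can be learned faster than by exhaustive search.

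\subsection{Technical overview}

\paragraph{Planting in the transpose.}
With $d=kn$, an instance is a square matrix, and its transpose is an instance of the same shape. The receiver plants a solution among the rows and publishes the matrix. To encrypt a $1$, the sender picks $k-1$ secret columns and outputs a new column that completes them to a solution. To encrypt a $0$, the sender outputs a random column. Both the key and the ciphertext look random by the same assumption.

Now consider the $k\times k$ submatrix formed by the receiver's rows and the sender's columns, including the new one. Its $k$ rows are correlated because of the sender, and its $k-1$ old columns are correlated because of the receiver. Together these force a correlation in the new column. Its strength does not depend on $n$, so the receiver can detect it with a few repetitions.

\paragraph{From an attack to a learner.}
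Random examples of a junta can be turned into arbitrarily many fresh coordinates of a noisy planted instance, whose solution is the support of one Fourier coefficient. The idea of isolating a coefficient is due to Feldman et al.~\cite{FGKP09}; we implement it by color-coding~\cite{AYZ95}. Because fresh coordinates are available, even a small distinguishing advantage is enough to run the binary search of~\cite{KPR25}.

\paragraph{Removing the noise.}
The planted vectors obtained from a junta are only slightly anticorrelated, while those of~\cite{KPR25} are exactly orthogonal. Taking the AND of several coordinates lowers the density, preserves $(k-1)$-wise independence, and makes the noise decay exponentially. Some noise always remains, and for slowly growing $\alpha$ it is statistically visible. We handle it by viewing an algorithm's acceptance probability as a polynomial in the noise level. This polynomial is close to one of degree $O(\log n)$. By Chebyshev extrapolation, an algorithm that works without noise keeps advantage $n^{-o(1)}$ at some noise level that we can produce.

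\subsection{Open problems}

\paragraph{Encryption from the original conjecture.}
We do not obtain superquadratic security from~\eqref{eq:kpr} with constant $k$. There the correlation in our decryption test is about $n^{-k}$, so decrypting costs more than exhaustive search. We also need the dimension to be comparable to the list size in order to transpose. Can either requirement be removed?

\paragraph{Larger juntas.}
Improving the factor $2^{O(k^2)}$ to $2^{O(k)}$, in both the scheme and the reduction, would base encryption on the hardness of learning $O(\log n)$-juntas in polynomial time.

\section{The planted distribution with noise}

Logarithms are base $2$. We work on a randomized word RAM in which flipping a coin of a given bias takes one step. Throughout, $2\le k\le n$, $p\in(0,1/2]$, and $\theta\in[0,1]$. Put
\[
r=\frac{p}{1-p},\qquad \phi(1)=1,\qquad \phi(0)=-r .
\]
Then $|\phi|\le 1$, and a $p$-biased bit $x$ satisfies $\E\phi(x)=0$ and $\E\phi(x)^2=r$. Let $\mu_p$ be the distribution of $k$ independent $p$-biased bits, and define
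\[
\Pk_{k,p,\theta}(x)=\mu_p(x)\Bigl(1-\theta\prod_{\ell=1}^k\phi(x_\ell)\Bigr),\qquad x\in\{0,1\}^k .
\]
For $\theta=1$ this is the distribution of one coordinate of the planted vectors in~\cite{KPR25}. For $\theta=0$ it is $\mu_p$. For $p=1/2$ it is a noisy parity constraint. The following lemma extends the uniqueness theorem of~\cite{KPR25} to all $\theta$.

\begin{lemma}\label{lem:unique}
$\Pk_{k,p,\theta}$ is the unique distribution on $\{0,1\}^k$ under which any $k-1$ bits are independent and $p$-biased, and $1^k$ has probability $(1-\theta)p^k$. Under this distribution, $\E\prod_{\ell}\phi(x_\ell)=-\theta r^k$.
\end{lemma}
\begin{proof}
The function $\Pk_{k,p,\theta}$ is nonnegative because $|\phi|\le1$, and it sums to $1$ because $\phi$ has mean zero. The products $\phi_S(x)=\prod_{\ell\in S}\phi(x_\ell)$, for $S\subseteq[k]$, form an orthogonal basis under $\mu_p$, with $\E\phi_S^2=r^{|S|}$. Hence the density of any distribution $Q$ with respect to $\mu_p$ is $\sum_S r^{-|S|}\E_Q[\phi_S]\,\phi_S$.

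The condition on $k-1$ bits is equivalent to $\E_Q[\phi_S]=0$ for all $S\notin\{\emptyset,[k]\}$. In other words, the density is $1-\theta'\phi_{[k]}$, where $\E_Q[\phi_{[k]}]=-\theta' r^k$. Since $\phi_{[k]}(1^k)=1$, we have $Q(1^k)=(1-\theta')p^k$, which determines $\theta'$.
\end{proof}

We can therefore sample $k-1$ vectors with independent $p$-biased entries and then sample the last one from its conditional distribution.

\paragraph{$\Complete(u_1,\ldots,u_{k-1})$:}
\begin{enumerate}
\item For each coordinate $j$ independently, set $v[j]=1$ with probability $p\bigl(1-\theta\prod_{\ell<k}\phi(u_\ell[j])\bigr)$, and set $v[j]=0$ otherwise.
\item Return $v$.
\end{enumerate}
Since $\phi(x)=(x-p)/(1-p)$, the output satisfies
\begin{equation}\label{eq:complete}
\E\phi(v[j])=-\theta r\prod_{\ell<k}\phi(u_\ell[j]).
\end{equation}

We write $\bU=(U_1,\ldots,U_k)$ for an instance, and $U_{\ell,i}\in\{0,1\}^d$ for the $i$-th vector of its $\ell$-th list. Under $\Model$, all entries are independent and $p$-biased. An instance \emph{planted at} $\bs\in[n]^k$ is obtained from $\Model$ by replacing $U_{k,s_k}$ with $\Complete(U_{1,s_1},\ldots,U_{k-1,s_{k-1}})$. Under $\Planted$, the location $\bs$ is uniform. Under $\Pinned$, we have $s_k=1$ and the other indices are uniform.

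To \emph{resample} a vector is to replace it with fresh $p$-biased bits. By Lemma~\ref{lem:unique}, resampling a set of vectors turns an instance planted at $\bs$ into a sample from $\Model$ if the set contains a planted vector. Otherwise the distribution does not change.

The \emph{advantage} of an algorithm in distinguishing two distributions is the absolute difference of its acceptance probabilities. A \emph{planted} (resp.\ \emph{pinned}) \emph{distinguisher} distinguishes $\Planted$ (resp.\ $\Pinned$) from $\Model$.

\begin{lemma}\label{lem:pin}
A planted distinguisher with advantage $\eps$ gives a pinned distinguisher with advantage $\eps$. A pinned distinguisher with advantage $\eps$ gives a planted distinguisher with advantage $\eps/n$. In both cases the running time increases by $O(knd)$.
\end{lemma}
\begin{proof}
For the first claim, permute $U_k$ at random. For the second, move a uniformly random vector of $U_k$ to position $1$ and resample the rest of $U_k$. This preserves $\Model$. It maps $\Planted$ to $\Pinned$ if we chose the planted vector, which happens with probability $1/n$, and to $\Model$ otherwise.
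\end{proof}

\section{Conjectured hard problems}

We call a distinguishing problem \emph{$c$-hard} if no algorithm running in time $O(n^c)$ has advantage at least $n^{-c}$ for infinitely many $n$. Any one of the following three hypotheses will suffice.

\begin{hypothesis}[Planted $k$-OV in dimension $kn$]\label{hyp:ov}
For every $c$ there are constants $k$ and $p$ such that distinguishing $\Planted$ from $\Model$, with $\theta=1$ and $d=kn$, is $c$-hard.
\end{hypothesis}

In \emph{planted $k$-SUM with $b$ bits}, the input consists of $k$ lists of $n$ elements of $\mathbb{Z}_{2^b}$. In the model case all elements are independent and uniform. In the planted case, one uniformly random position is chosen in each list, and the element chosen in the last list is reset so that the $k$ chosen elements sum to zero.

\begin{hypothesis}[Planted $k$-SUM with long integers]\label{hyp:sum}
For every $c$ there is a constant $k$ such that planted $k$-SUM with $kn\lceil\log^2n\rceil$ bits is $c$-hard.
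\end{hypothesis}

The integers here are much longer than the $O(\log n)$ bits of the usual average-case $k$-SUM conjecture. We do not claim that the usual conjecture implies this hypothesis.

An algorithm \emph{learns $k$-juntas} on $n$ variables if, for every $k$-junta $f\colon\{\pm1\}^n\to\{\pm1\}$, given independent examples $(x,f(x))$ with $x$ uniform, it identifies $f$ exactly with probability at least $2/3$. Drawing an example takes $n$ steps.

\begin{hypothesis}[Juntas]\label{hyp:junta}
For every $c$ there is a constant $k$ such that no algorithm running in time $O(n^c)$ learns $k$-juntas for infinitely many $n$.
\end{hypothesis}

All our reductions keep $n$ unchanged. So if hardness is assumed only for infinitely many $n$, security follows for infinitely many $n$. The reductions apply equally to nonuniform algorithms.

\section{The encryption scheme}

Let $\theta>0$ and $d=kn$, and identify the coordinates with the pairs in $[k]\times[n]$. The \emph{transpose} $\bU^\top$ of an instance is defined by
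\[
U^\top_{\ell,i}[m,j]=U_{m,j}[\ell,i].
\]
Transposition is its own inverse and preserves $\Model$. Set
\[
\gamma=2^{-k}\theta^{2k}r^{k^2},\qquad M=\bigl\lceil 8\gamma^{-2}\log^2n\bigr\rceil .
\]
We call the parameters \emph{admissible} if $n\theta^2r^{2k}\ge 8\log^2n$. The scheme $\Pi(k,p,\theta)$ encrypts one bit; longer messages are encrypted bit by bit.

\paragraph{$\Gen$:}
\begin{enumerate}
\item Sample $\bU$ from $\Pinned$, and let $\bs$ be the planted location.
\item Return the public key $\bU$ and the secret key $\bs$.
\end{enumerate}

\paragraph{$\Enc(\bU,b)$:}
\begin{enumerate}
\item For each $a\in[M]$ independently:
\begin{enumerate}
\item If $b=0$, let $v_a$ be a vector of $kn$ independent $p$-biased bits.
\item If $b=1$, choose $t_1,\ldots,t_{k-1}\in[n]$ uniformly, and let $v_a=\Complete(U^\top_{1,t_1},\ldots,U^\top_{k-1,t_{k-1}})$.
\end{enumerate}
\item Return $(v_1,\ldots,v_M)$.
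\end{enumerate}

\paragraph{$\Dec(\bs,v_1,\ldots,v_M)$:}
\begin{enumerate}
\item For each $a\in[M]$, compute $Z_a=\prod_{m=1}^k\phi(v_a[m,s_m])$.
\item Return $1$ if $\frac1M\sum_aZ_a\le-\gamma/2$, and return $0$ otherwise.
\end{enumerate}

All three algorithms run in time $O(N)$, where $N=k^2n^2+k^2Mn$. For constant $k$, $p$, and $\theta$, the parameters are admissible for large $n$, and we have $M=O(\log^2n)$ and $N=O(n^2)$.

\begin{lemma}[Correctness]\label{lem:correct}
For admissible parameters, each bit is decrypted correctly except with probability at most $k\,e^{-\log^2n}$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, an average of $h$ independent variables in $[-1,1]$ deviates from its mean by $\eta$ or more, in a given direction, with probability at most $e^{-h\eta^2/2}$. Given the keys, the $Z_a$ are independent and lie in $[-1,1]$. If $b=0$, they have mean zero, so the error probability is at most $e^{-M\gamma^2/8}\le e^{-\log^2n}$.

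Now let $b=1$. For $\ell<k$, define
\[
\Phi(\ell,i)=\prod_{m=1}^k\phi(U_{m,s_m}[\ell,i]),\qquad A_\ell=\frac1n\sum_{i=1}^n\Phi(\ell,i).
\]
The variables $\Phi(\ell,i)$ are independent, and by Lemma~\ref{lem:unique} they have mean $-\theta r^k$. By admissibility and a union bound, except with probability $(k-1)e^{-\log^2n}$ we have
\begin{equation}\label{eq:goodkey}
A_\ell\le-\theta r^k/2\qquad\text{for all }\ell<k.
\end{equation}
Fix keys satisfying~\eqref{eq:goodkey}. Given $t_1,\ldots,t_{k-1}$, the entries of $v_a$ are independent, so~\eqref{eq:complete} gives
\[
\E[Z_a\mid t_1,\ldots,t_{k-1}]
=\prod_{m=1}^k\Bigl(-\theta r\prod_{\ell<k}\phi(U_{m,s_m}[\ell,t_\ell])\Bigr)
=(-\theta r)^k\prod_{\ell<k}\Phi(\ell,t_\ell).
\]
Averaging over the independent indices $t_\ell$ yields $\E Z_a=(-\theta r)^k\prod_{\ell<k}A_\ell$. This is a product of $2k-1$ negative numbers, and therefore
\[
\E Z_a\le-(\theta r)^k(\theta r^k/2)^{k-1}=-2^{1-k}\theta^{2k-1}r^{k^2}\le-\gamma .
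\]
With such keys, decryption fails with probability at most $e^{-M\gamma^2/8}\le e^{-\log^2n}$.
\end{proof}

\section{Security from planted $k$-OV}

An \emph{attack} is an algorithm that distinguishes $(\bU,\Enc(\bU,1))$ from $(\bU,\Enc(\bU,0))$, where $\bU$ is produced by $\Gen$. The scheme is \emph{$c$-secure} if this problem is $c$-hard. When $N=O(n^2)$, a $c$-secure scheme withstands attacks running in time $O(N^{c/2})$ for $N=\Theta(n^2)$. A \emph{standard} public-key encryption scheme is one that runs in polynomial time, has negligible decryption error, and is $c$-secure for every $c$.

\begin{theorem}\label{thm:security}
An attack on $\Pi(k,p,\theta)$ with time $T$ and advantage $\eps$ gives a pinned distinguisher with advantage $\eps/(M+2)$, and a planted distinguisher with advantage $\eps/(n(M+2))$. Both are for the same $k,p,\theta$ and dimension $d=kn$, and both run in time $T+O(N)$.
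\end{theorem}
\begin{proof}
Let $\cA$ be the attack, and let $q_b$ be its acceptance probability on a real key and an encryption of $b$. For $0\le a\le M$, let $h_a$ be its acceptance probability when the key is drawn from $\Model$, the vectors $v_1,\ldots,v_a$ are generated as for $b=1$, and the others as for $b=0$.

We define $M+2$ algorithms that take an instance $\bW$. For each we compute its \emph{gain}, meaning its acceptance probability under $\Pinned$ minus its acceptance probability under $\Model$.
\begin{itemize}
\item $\cD_0$ returns $1-\cA(\bW,\Enc(\bW,0))$. Its gain is $h_0-q_0$.

\item For $1\le a\le M$, the algorithm $\cD_a$ sets $v_a=W_{k,1}$. It obtains $\bV$ from $\bW$ by resampling the whole last list, and sets $\bU=\bV^\top$. Using the key $\bU$, it generates $v_1,\ldots,v_{a-1}$ as for $b=1$ and $v_{a+1},\ldots,v_M$ as for $b=0$. It returns $\cA(\bU,v_1,\ldots,v_M)$.

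Under both distributions of $\bW$, the key $\bU$ is distributed as $\Model$. Under $\Model$, the vector $v_a$ is $p$-biased and independent of $\bU$. Under $\Pinned$, it is the output of $\Complete$ on uniformly chosen vectors from the first $k-1$ lists of $\bV=\bU^\top$, exactly as in an encryption of $1$. Hence the gain is $h_a-h_{a-1}$.

\item $\cD_{M+1}$ returns $\cA(\bW,\Enc(\bW,1))$. Its gain is $q_1-h_M$.
\end{itemize}
The gains add up to $q_1-q_0$, so running a uniformly random $\cD_a$ has advantage $\eps/(M+2)$. Lemma~\ref{lem:pin} gives the planted distinguisher.
\end{proof}

\begin{corollary}\label{cor:ov}
Under Hypothesis~\ref{hyp:ov}, for every $c$ there is a $c$-secure public-key encryption scheme with negligible decryption error whose algorithms run in time $O(n^2)$.
\end{corollary}
\begin{proof}
We may assume $c\ge2$. Take $k$ and $p$ for which the planted problem is $(c+2)$-hard, and use $\Pi(k,p,1)$. Since $M=O(\log^2n)$, an attack with time $O(n^c)$ and advantage $n^{-c}$ would give a planted distinguisher with time $O(n^c)$ and advantage at least $n^{-c-2}$, for large $n$.
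\end{proof}

\subsection{Logarithmic $k$}

With $d=kn$, equation~\eqref{eq:kpr} gives $\alpha=kn/\log n$ and $p^k=q$, where $q=1-n^{-2/n}$. Choose $k=\lfloor\log(1/q)\rfloor-1$. Then $k=\log n-\log\log n-O(1)$.

\begin{corollary}\label{cor:log}
If the planted $k$-OV problem of~\cite{KPR25} with these $k$ and $\alpha$ is $c$-hard for every $c$, then $\Pi(k,p,1)$ is a standard public-key encryption scheme.
\end{corollary}
\begin{proof}
We have $2^{-k-2}<p^k\le2^{-k-1}$. Thus $p<1/2$ and $1/r=1/p-1<2^{1+2/k}-1\le1+4/k$. It follows that $r^{2k}\ge e^{-8}$, so the parameters are admissible for large $n$. Also $\gamma\ge2^{-k}e^{-4k}\ge n^{-7}$, so $M$ and $N$ are polynomial in $n$. Apply Lemma~\ref{lem:correct} and Theorem~\ref{thm:security}.
\end{proof}

\section{Security from planted $k$-SUM}

We turn each digit of a long integer into one coordinate. Treating the carries as a small error is an idea of Lyubashevsky, Palacio, and Segev~\cite{LPS10}, who used it for Subset Sum.

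\begin{theorem}\label{thm:sum}
Hypothesis~\ref{hyp:sum} implies Hypothesis~\ref{hyp:ov}, and hence the conclusion of Corollary~\ref{cor:ov}.
\end{theorem}
\begin{proof}
Fix $k$, and let $h=\lceil\log k\rceil+1$, $p=2^{-h}$, $g=\lceil\log^2n\rceil$, and $d=kn$. Write each integer with $d$ digits in base $2^g$, and map it to a vector with one bit per digit. In lists $1,\ldots,k-1$, the bit is $1$ if and only if the digit lies in $[0,2^{g-h})$. In list $k$, it is $1$ if and only if the digit lies in $[2^{g-1},2^{g-1}+2^{g-h})$. Uniform integers are mapped to vectors with independent $p$-biased entries, so the model case is mapped to $\Model$.

In the planted case, let $y_\ell[j]$ be the $j$-th digit of the planted integer in list $\ell$. Define $y'[j]=-\sum_{\ell<k}y_\ell[j]\bmod 2^g$. Then $y_k[j]=y'[j]-c_j\bmod 2^g$, where the carry $c_j$ lies in $\{0,\ldots,k-1\}$. The digits $y_k[j]$ and $y'[j]$ give the same bit unless $y'[j]\bmod2^{g-h}<k$. As $y'[j]$ is uniform, this has probability at most $k2^{h-g}$. So using $y'$ in place of $y_k$ changes the output distribution by at most $dk2^{h-g}=n^{-\omega(1)}$ in statistical distance.

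After this change the coordinates are independent, and in each coordinate any $k-1$ of the $k$ digits are independent and uniform. If all $k$ bits were $1$, the sum of the digits would lie in $[2^{g-1},2^{g-1}+k2^{g-h})\subseteq[2^{g-1},2^g)$. This is impossible, because the sum is divisible by $2^g$. By Lemma~\ref{lem:unique}, the output is now exactly $\Planted$ with $\theta=1$.

The map takes time $\Olog(n^2)$. Hence, for $c\ge2$, if planted $k$-SUM is $(c+1)$-hard, then planted $k$-OV with these parameters is $c$-hard.
\end{proof}

\section{Search-to-decision reduction with fresh coordinates}

A \emph{$(k,p,\theta)$-source} has a fixed secret $\bs\in[n]^k$ with $s_k=1$. Each query takes $kn$ steps and returns one fresh coordinate of an instance planted at $\bs$. That is, it returns $kn$ bits, of which the $k$ bits at $\bs$ follow $\Pk_{k,p,\theta}$ and the rest are independent and $p$-biased.

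The next lemma is the binary search of~\cite{KPR25}, with each call to the decision algorithm replaced by an estimate of its acceptance probability.

\begin{lemma}\label{lem:search}
Let $\cD$ be a pinned distinguisher for $k,p,\theta$ and dimension $d$, with time $T$ and advantage at least $\eps$. Given $\eps$, we can recover the secret of any $(k,p,\theta)$-source with probability at least $9/10$ in time $O(k\eps^{-2}(T+knd)\log^2n)$.
\end{lemma}
\begin{proof}
For $\ell<k$ and $H\subseteq[n]$, consider the following experiment. Draw $d$ coordinates from the source, resample the vectors $U_{\ell,i}$ with $i\in H$, and permute each of the first $k-1$ lists independently at random. Then run $\cD$. Its input is distributed exactly as $\Model$ if $s_\ell\in H$, and exactly as $\Pinned$ otherwise.

Estimate the acceptance probability of this experiment, and that of $\cD$ on $\Model$, each with error less than $\eps/4$. The two estimates differ by less than $\eps/2$ if and only if $s_\ell\in H$. So binary search finds $s_1,\ldots,s_{k-1}$ from at most $k\lceil\log n\rceil$ estimates. By Hoeffding's inequality and a union bound, $O(\eps^{-2}\log n)$ runs per estimate make all of them accurate with probability at least $9/10$.
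\end{proof}

\section{Security from learning juntas}

In this section $p=1/2$. Thus $r=1$, and we identify bits with signs through $\phi$. For $f\colon\{\pm1\}^n\to\{\pm1\}$ and $S\subseteq[n]$, let $\hat f(S)=\E_x[f(x)\prod_{i\in S}x_i]$.

Feldman et al.~\cite{FGKP09} reduce learning juntas to learning sparse noisy parities. We prove a version whose output has exactly our list structure and a single, known noise level.

\begin{lemma}\label{lem:junta}
Suppose that the secret of any $(k,1/2,2^{1-k})$-source can be recovered with probability at least $2/3$ in time $T$. Then $(k-1)$-juntas can be learned in time $k^{O(k)}(T+n)$.
\end{lemma}
\begin{proof}
Let $J$ be the set of variables on which $f$ depends, so $|J|\le k-1$. Each $\hat f(S)$ is an integer multiple of $2^{1-k}$, and it vanishes unless $S\subseteq J$.

A \emph{trial} starts with three uniformly random choices: a size $j\in[k-1]$, one of the $2^k$ nonzero multiples $a$ of $2^{1-k}$ in $[-1,1]$, and a coloring $\kappa\colon[n]\to\{0,1,\ldots,j\}$. It then runs the recovery algorithm for at most $T$ steps. To answer a query, it draws an example $(x,f(x))$, uniform signs $\sigma_1,\ldots,\sigma_{k-1}$, and a sign $\tau$ with mean $-2^{1-k}/a$, all fresh and independent. It returns the coordinate $y$ defined by
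\begin{align*}
y_{\ell,i}&=\sigma_\ell x_i &&\text{for }1\le\ell\le j\text{ and }\kappa(i)=\ell,\\
y_{\ell,1}&=\sigma_\ell &&\text{for }j<\ell<k,\\
y_{k,1}&=\tau f(x)\,\sigma_1\cdots\sigma_{k-1},
\end{align*}
with fresh uniform signs in all other positions. If the algorithm returns $\bs$, the trial records the set $\{s_1,\ldots,s_j\}$.

Fix a nonempty $S$ with $\hat f(S)\ne0$. Call the trial \emph{good} for $S$ if $j=|S|$, $a=\hat f(S)$, and $\kappa$ maps $S$ bijectively to $[j]$ and maps $J\setminus S$ to $0$. This has probability at least $(2k)^{-k}$. In a good trial, let $s_\ell$ be the element of $S$ with color $\ell$ for $\ell\le j$, and let $s_\ell=1$ for $\ell>j$. We claim that the answers form a $(k,1/2,2^{1-k})$-source with secret $\bs$.

Each entry outside $\bs$ is either a fresh sign, or has the form $\sigma_\ell x_i$ with $i\notin J$, where $x_i$ affects no other entry. So these entries are uniform and independent, also of the entries at $\bs$.

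For the entries at $\bs$, consider $\E\prod_{\ell\in L}y_{\ell,s_\ell}$ for nonempty $L\subseteq[k]$. Among these entries, $\sigma_\ell$ occurs only in $y_{\ell,s_\ell}$ and in $y_{k,1}$. The expectation thus vanishes unless, for every $\ell<k$, the set $L$ contains both or neither of $\ell$ and $k$. This leaves only $L=[k]$, where the expectation is $\E[\tau]\,\hat f(S)=-2^{1-k}$. These moments determine the distribution, and they are the moments of $\Pk_{k,1/2,2^{1-k}}$. This proves the claim.

A trial therefore records $S$ with probability at least $\frac23(2k)^{-k}$. After $Q=6k(2k)^k$ trials, all nonempty sets with a nonzero coefficient have been recorded, except with probability at most $2^{k-1}e^{-4k}<1/10$.

Finally, use $O(4^k\log Q)$ new examples to estimate $\hat f$ on $\emptyset$ and on every recorded set. With probability at least $9/10$, all errors are less than $2^{-k}$. Rounding to the nearest multiple of $2^{1-k}$ then gives these coefficients exactly, and with them the Fourier expansion of $f$.
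\end{proof}

\begin{theorem}[Encryption from juntas]\label{thm:junta}
Let $n\ge 2\cdot4^{k}\log^2n$. The scheme $\Pi(k,1/2,2^{1-k})$ runs in time $2^{O(k^2)}n^2$ and has decryption error at most $k\,e^{-\log^2n}$. An attack on it with time $T$ and advantage at least $\eps$ gives an algorithm that, given $\eps$, learns $(k-1)$-juntas in time
\[
2^{O(k^2)}\,\eps^{-2}\,(T+n^2)\log^6n .
\]
\end{theorem}
\begin{proof}
The condition on $n$ is admissibility. We have $\gamma=2^{-k-2k(k-1)}$, so $M=2^{O(k^2)}\log^2n$ and $N=2^{O(k^2)}n^2$. Lemma~\ref{lem:correct} bounds the error. Theorem~\ref{thm:security} turns the attack into a pinned distinguisher with time $T+O(N)$ and advantage at least $\eps/(M+2)$. By Lemma~\ref{lem:search}, we can recover the secret of any $(k,1/2,2^{1-k})$-source in time $O(kM^2\eps^{-2}(T+N)\log^2n)$. Now apply Lemma~\ref{lem:junta}.
\end{proof}

\begin{corollary}\label{cor:junta}
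\leavevmode
\begin{enumerate}
\item Under Hypothesis~\ref{hyp:junta}, for every $c$ there is a $c$-secure public-key encryption scheme with negligible decryption error whose algorithms run in time $O(n^2)$.
\item If no polynomial-time algorithm learns $\lceil\sqrt{\log n}\rceil$-juntas for infinitely many $n$, then standard public-key encryption exists. Hypothesis~\ref{hyp:junta} implies this premise.
\end{enumerate}
\end{corollary}
\begin{proof}
For fixed $k$ and $c\ge2$, an attack with time $O(n^c)$ and advantage $n^{-c}$ gives a learner with time $O(n^{3c+1})$. Choose $k$ so that no such learner exists for $(k-1)$-juntas.

For the second part, take $k=\lceil\sqrt{\log n}\rceil+1$. The condition in Theorem~\ref{thm:junta} holds for large $n$, and $2^{O(k^2)}$ is polynomial in $n$. Lastly, a polynomial-time learner for $\lceil\sqrt{\log n}\rceil$-juntas would handle every constant size with one exponent, contradicting Hypothesis~\ref{hyp:junta}.
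\end{proof}

\section{From juntas to planted $k$-OV in low dimension}

We now return to the noiseless distribution with the parameters~\eqref{eq:kpr}. We assume that the reduction is given $d$ and $p$.

\begin{theorem}\label{thm:low}
Fix $k\ge2$ and $\alpha=\omega(1)$. Suppose an algorithm running in time $T$ decides planted $k$-OV, with $\theta=1$ and parameters~\eqref{eq:kpr}, with a constant success probability above $1/2$ on each of $\Model$ and $\Planted$. Then $(k-1)$-juntas can be learned in time $(T+nd)\,n^{o(1)}$.
\end{theorem}

The proof uses two lemmas. The first trades density for noise.

\begin{lemma}\label{lem:and}
Let $m\ge1$, $p\le2^{-m}$, and $0\le\theta\le1-(1-\theta_0)^m$. A $(k,1/2,\theta_0)$-source can simulate a $(k,p,\theta)$-source with the same secret in time $O(mkn)$ per query.
\end{lemma}
\begin{proof}
Draw $m$ coordinates. In each of the $kn$ positions, take the AND of the $m$ bits and of one fresh $(2^mp)$-biased bit. The bits outside the secret are independent and $p$-biased, and so are any $k-1$ of the bits at the secret. All $k$ bits at the secret are $1$ with probability
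\[
\bigl((1-\theta_0)2^{-k}\bigr)^m(2^mp)^k=(1-\theta_0)^mp^k .
\]
By Lemma~\ref{lem:unique}, they follow $\Pk_{k,p,\theta^*}$ with $\theta^*=1-(1-\theta_0)^m$. To get $\theta<\theta^*$, keep this coordinate with probability $\theta/\theta^*$, and otherwise return $kn$ fresh $p$-biased bits.
\end{proof}

The second lemma shows that every algorithm tolerates a little noise.

\begin{lemma}\label{lem:cheb}
Fix $k,p,d$ and an algorithm $\cD$. Let $a(\theta)$ be its acceptance probability under $\Pinned$ with parameter $\theta$. Let $\delta\in[0,1)$, let $D\ge4e\,dr^k$ be an integer, and put $\theta_i=(1-\delta)(1+\cos(i\pi/D))/2$ for $0\le i\le D$. Then
\[
\max_i|a(\theta_i)-a(0)|\ \ge\ \Bigl(\frac{1-\sqrt\delta}{1+\sqrt\delta}\Bigr)^{D}\bigl(|a(1)-a(0)|-2^{-D}\bigr)-2^{-D}.
\]
\end{lemma}
\begin{proof}
For a location $\bs$, let $\Phi_j=\prod_\ell\phi(U_{\ell,s_\ell}[j])$. An instance planted at $\bs$ has density $\prod_{j\le d}(1-\theta\Phi_j)$ with respect to $\Model$. Hence $a(\theta)=\sum_{i}c_i\theta^i$, with
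\[
c_i=(-1)^i\,\E\bigl[\cD(\bU)\,e_i(\Phi_1,\ldots,\Phi_d)\bigr].
\]
Here $e_i$ is the $i$-th elementary symmetric polynomial. The expectation is over $\bU\sim\Model$, an independent pinned location $\bs$, and the coins of $\cD$.

Under $\Model$, the $\Phi_j$ are independent with mean $0$ and variance $r^k$. By the Cauchy--Schwarz inequality,
\[
|c_i|\le\Bigl(\binom di r^{ki}\Bigr)^{1/2}\le\Bigl(\frac{e\,dr^k}{i}\Bigr)^{i/2}\le2^{-i}\qquad\text{for }i>D.
\]
So the polynomial $g(\theta)=\sum_{i=1}^Dc_i\theta^i$ is within $2^{-D}$ of $a(\theta)-a(0)$ on $[0,1]$.

We use a classical property of the Chebyshev polynomial $T_D$. Let $x_i=\cos(i\pi/D)$, and let $L_i$ be the Lagrange basis polynomials for these nodes. For $x\ge1$ we have $(-1)^iL_i(x)\ge0$, and $T_D(x_i)=(-1)^i$. Therefore
\[
\sum_i|L_i(x)|=T_D(x)\le\bigl(x+\sqrt{x^2-1}\bigr)^D .
\]
The substitution $x=2\theta/(1-\delta)-1$ sends $\theta_i$ to $x_i$, and sends $1$ to $(1+\delta)/(1-\delta)$. Interpolating $g$ at the points $\theta_i$ thus gives
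\[
|g(1)|\le\Bigl(\frac{1+\sqrt\delta}{1-\sqrt\delta}\Bigr)^D\max_i|g(\theta_i)| .
\]
Replacing $g$ by $a-a(0)$, with error at most $2^{-D}$ on each side, proves the lemma.
\end{proof}

We can now prove Theorem~\ref{thm:low}.

\begin{proof}[Proof of Theorem~\ref{thm:low}]
The given algorithm is a planted distinguisher with some constant advantage $\eps>0$. By Lemma~\ref{lem:pin}, we get a pinned distinguisher $\cD$ with time $T+O(nd)$. Note that $a(0)$ is its acceptance probability under $\Model$, so $|a(1)-a(0)|\ge\eps$.

Let $\theta_0=2^{1-k}$, $m=\min\{\lfloor\log(1/p)\rfloor,\lceil\log n\rceil\}$, and $\delta=(1-\theta_0)^m$. Since $\alpha\to\infty$, we have $p\to0$, and hence $m\to\infty$ and $\delta\to0$. From~\eqref{eq:kpr},
\[
dr^k\le2^kdp^k\le-2^kd\ln(1-p^k)=2^{k+1}k\ln n .
\]
We may therefore apply Lemma~\ref{lem:cheb} with $D=\lceil2^{k+5}k\ln n\rceil$. Here $2^{-D}\le1/n$. Moreover, $((1-\sqrt\delta)/(1+\sqrt\delta))^D=n^{-o(1)}$, because $D=O(\log n)$ and $\delta\to0$. So at some $\theta_i\le1-\delta$, the advantage of $\cD$ is at least the explicit bound $\eps'=n^{-o(1)}$ given by that lemma.

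Suppose we are given a $(k,1/2,\theta_0)$-source. For each of the $D+1$ values $\theta_i$, simulate a $(k,p,\theta_i)$-source by Lemma~\ref{lem:and}, and run the procedure of Lemma~\ref{lem:search} with the bound $\eps'$. This takes total time $(T+nd)\,n^{o(1)}$. With probability at least $9/10$, one of the $D+1$ outputs is the secret.

To recognize it, return to the original source, and consider the product of the $k$ signs at a candidate location. Its mean is $-\theta_0$ at the secret. At any other location its mean is $0$, since at least one factor is an independent uniform sign. So $O(\log D)$ further queries classify all candidates correctly with probability at least $9/10$.

We have recovered the secret with probability at least $4/5$, and Lemma~\ref{lem:junta} completes the proof.
\end{proof}

\section{Oblivious transfer}\label{sec:ot}

For $p=1/2$, a sample from $\Model$ is just a string of coin flips. The standard construction of oblivious transfer from keys that can be sampled without a trapdoor, which goes back to~\cite{EGL85}, therefore applies. The sender holds bits $b_0,b_1$, and the receiver holds a choice $\sigma\in\{0,1\}$.

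\paragraph{Protocol:}
\begin{enumerate}
\item The receiver samples $(\bU^\sigma,\bs)$ using $\Gen$, samples $\bU^{1-\sigma}$ from $\Model$, and sends $(\bU^0,\bU^1)$.
\item The sender replies with $\Enc(\bU^0,b_0)$ and $\Enc(\bU^1,b_1)$.
\item The receiver decrypts $b_\sigma$ using $\bs$.
\end{enumerate}

\begin{theorem}
With the parameters and under the assumptions of either part of Corollary~\ref{cor:junta}, this protocol is an oblivious transfer against semi-honest parties, with the same bounds on running time, error, and security.
\end{theorem}
\begin{proof}
Correctness is Lemma~\ref{lem:correct}. Suppose the sender distinguishes $\sigma=0$ from $\sigma=1$ with advantage $\eps$. Passing through the hybrid in which both keys come from $\Model$ gives a pinned distinguisher with advantage $\eps/2$.

Suppose instead that the receiver distinguishes the two values of $b_{1-\sigma}$ with advantage $\eps$. Its coins for $\bU^{1-\sigma}$ are that key itself, and the rest of its view can be simulated. So it distinguishes encryptions of $0$ and $1$ under a key drawn from $\Model$. In the notation of the proof of Theorem~\ref{thm:security}, this means $|h_M-h_0|=\eps$. A random one of $\cD_1,\ldots,\cD_M$ is then a pinned distinguisher with advantage $\eps/M$.

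In both cases, Lemmas~\ref{lem:search} and~\ref{lem:junta} give a learner with the running time stated in Theorem~\ref{thm:junta}.
\end{proof}

\end{document}
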